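\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsthm, amsmath, amsfonts, amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.3in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\diag}{diag}

\title{Polynomial error terms for equiangular lines with a fixed angle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $N_\alpha(n)$ be the largest number of lines in $\RR^n$ with pairwise angle $\arccos\alpha$. We show that whenever $N_\alpha(n)=n+o(n)$, the error term is $O(n^{1-c})$ for some $c=c(\alpha)>0$, and that for infinitely many such $\alpha$ it is $\Omega(n^{1/3})$. The previous bounds were $O(n/\log\log n)$, due to Jiang, Tidor, Yao, Zhang, and Zhao, and $\Omega(\log\log n)$, due to Schildkraut. Along the way we determine which numbers above $3/\sqrt2$ are spectral radii of graphs. We also determine which fixed positive numbers can be second eigenvalues of multiplicity $n^{1-o(1)}$ in connected $n$-vertex graphs of bounded degree; every integer from $3$ on is an example.
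\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Lines through the origin of $\RR^n$ are \emph{equiangular} when the angle between two of them does not depend on the pair. For $\alpha\in(0,1)$, write $N_\alpha(n)$ for the size of the largest such family with angle $\arccos\alpha$. We always have $N_\alpha(n)\ge n$. This paper concerns the growth of $N_\alpha(n)-n$ for fixed $\alpha$.

Jiang, Tidor, Yao, Zhang, and Zhao \cite{JTYZZ} found the main term of $N_\alpha(n)$. It depends on the following parameter of Jiang and Polyanskii \cite{JP}. Graphs are finite and simple, and the eigenvalues of a graph $G$ are those of its adjacency matrix $A_G$.

\begin{definition}
The \emph{spectral radius order} $k(\lambda)$ of $\lambda>0$ is the least order of a graph whose largest eigenvalue is $\lambda$. If there is no such graph, then $k(\lambda)=\infty$.
\end{definition}

\begin{theorem}[{\cite[Theorem 1.2 and Section 6]{JTYZZ}}]
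Let $\alpha\in(0,1)$ and $\lambda=(1-\alpha)/(2\alpha)$. If $k=k(\lambda)<\infty$, then $N_\alpha(n)=\lfloor k(n-1)/(k-1)\rfloor$ for large $n$. Otherwise $N_\alpha(n)=n+O_\alpha(n/\log\log n)$.
\end{theorem}

It was conjectured in \cite{JP,JTYZZ} that the last error term is bounded. Ge and Liu \cite{GL} proved this for $\lambda<3/\sqrt2$, but Schildkraut had shown that it fails in general.

\begin{theorem}[{\cite[Theorem 1.4 and its proof]{Sch}}]
Let $u\ge10^5$ be an integer and let $\lambda=(1-\alpha)/(2\alpha)=2\sqrt{u^2+1}-1$. Then $k(\lambda)=\infty$ and $N_\alpha(n)\ge n+\Omega(\log\log n)$.
\end{theorem}

To our knowledge, neither of the orders $\log\log n$ and $n/\log\log n$ has been improved since; see \cite{DLY} for recent work on the case $k(\lambda)=\infty$. Our main result replaces both by powers of $n$.

\begin{theorem}\label{thm:main}
Let $\alpha\in(0,1)$ and $\lambda=(1-\alpha)/(2\alpha)$.
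\begin{enumerate}[(a)]
\item If $k(\lambda)=\infty$, then $N_\alpha(n)\le n+O_\alpha(n^{1-c})$ for some $c=c(\alpha)>0$.
\item If $\lambda=2\sqrt{u^2+1}-1$ for an integer $u\ge10^5$, then for all large $n$,
$$n+\Omega_\alpha(n^{1/3})\le N_\alpha(n)\le n+O_\alpha\big(n^{2-\log(\lambda+2)/\log\lambda}\big).$$
\end{enumerate}
\end{theorem}

To prove (a) for every angle, we need to know when $k(\lambda)$ is infinite. Call $\lambda>0$ \emph{dominant} if it is an algebraic integer whose Galois conjugates all lie in the real interval $[-\lambda,\lambda]$. Positive spectral radii of graphs are dominant, by the Perron--Frobenius theorem. The converse fails just above $2$ \cite[Remark 6.2]{Sch}. We show that it holds beyond $3/\sqrt2$.

\begin{theorem}\label{thm:radius}
A real number $\lambda>3/\sqrt2$ has $k(\lambda)<\infty$ if and only if it is dominant.
\end{theorem}

Estes \cite{Est} showed that every totally real algebraic integer is \emph{some} eigenvalue of a graph. Salez \cite{Sal} showed that a tree suffices, and his result is an ingredient of our proof. Dong \cite{Dong} gives criteria of a different kind for spectral radii of graphs of prescribed maximum degree.

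Bounds on $N_\alpha(n)-n$ come from bounds on second eigenvalue multiplicity. Let $m_{\lambda,\Delta}(n)$ be the largest multiplicity of $\lambda$ as the second eigenvalue of a connected graph with at most $n$ vertices and maximum degree at most $\Delta$, or $0$ if there is no such graph. Estimating it is Question 6.4 of \cite{JTYZZ}, where the bound $O(n/\log\log n)$ is proved. Schildkraut \cite{Sch} obtained $\Omega(\log\log n)$ for infinitely many $\lambda$. Even when the eigenvalue may vary with $n$, the best earlier lower bound we know is $n^{1/2-o(1)}$, due to Haiman, Schildkraut, Zhang, and Zhao \cite{HSZZ}.

\begin{theorem}\label{thm:mult}
Fix $\lambda>0$.
\begin{enumerate}[(a)]
\item If $\lambda$ is dominant and exceeds $3/\sqrt2$, then for some $\Delta$ and all large $n$,
$$m_{\lambda,\Delta}(n)\ge n\exp\big(-O(\sqrt{\log n\log\log n})\big).$$
\item For any other $\lambda$, there is $c>0$ with $m_{\lambda,\Delta}(n)=O_{\lambda,\Delta}(n^{1-c})$ for every $\Delta$.
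\item If $\lambda=2\sqrt{u^2+1}-1$ for an integer $u\ge10^5$, then $m_{\lambda,12u+3}(n)=\Omega_\lambda(n^{1/3})$, and the graphs may be taken regular.
\end{enumerate}
\end{theorem}

Ge and Liu \cite{GL} proved that $m_{\lambda,\Delta}(n)$ is bounded for $\lambda<3/\sqrt2$, and asked how far this interval extends. Spectral radii of graphs are dense above $3/\sqrt2$ \cite{She}, so by (a) it extends no further.

We do not determine the correct exponent in Theorem~\ref{thm:main}(b), nor whether $c$ in Theorem~\ref{thm:main}(a) can be chosen independently of $\alpha$.

\section{Proof overview}\label{sec:overview}

We write $\lambda_1(M)\ge\lambda_2(M)\ge\cdots$ for the eigenvalues of a symmetric matrix $M$, $J$ for the all-ones matrix, and $L_G$ for the Laplacian of $G$. A graph is \emph{subcubic} if its degrees are at most $3$. In a multigraph, a loop adds $2$ to the degree and to the diagonal entry of the adjacency matrix.

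\subsection*{Non-dominant eigenvalues}
Conjugate eigenvalues of a graph have equal multiplicity, as used in \cite{JP}. If $\lambda$ has a conjugate $\lambda'<-\lambda$, then many copies of $\lambda'$ would make the trace of an odd power of $A_G$ negative. This gives a power saving. It also shows what a lower bound construction must contain: many eigenvalues that exceed the second eigenvalue in absolute value.

We obtain these by putting signed weights on a Ramanujan-type graph of Morgenstern. The signed matrix has $\Omega(n^{1/3})$ explicit top eigenvectors. They are modeled on the classical theta series of weight $1/2$, whose Laplace eigenvalue $3/16$ lies below the value $1/4$ that bounds the tempered spectrum. We then follow \cite{Sch} in using a $2$-lift \cite{BL} and a small integer matrix to move the eigenvalue to $2\sqrt{u^2+1}-1$.

\subsection*{Schur complements}
Call two real symmetric matrices \emph{equivalent} if they have the same nullity and the same number of negative eigenvalues. Congruent matrices are equivalent. If $X$ is positive definite, then
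$$\begin{pmatrix}X&Y\\Y^\intercal&Z\end{pmatrix}\quad\text{is equivalent to}\quad Z-Y^\intercal X^{-1}Y,$$
and we say that the coordinates of $X$ have been \emph{eliminated}. In the weighted Laplacian of a connected resistor network, we may eliminate all vertices outside a nonempty set. The result, the \emph{response} on that set, is again a weighted Laplacian.

\subsection*{Dominant eigenvalues}
The next proposition transfers constructions from Laplacians to adjacency matrices at a prescribed eigenvalue.

\begin{proposition}\label{prop:simulate}
Let $\lambda>3/\sqrt2$ be dominant. There is a constant $C$ with the following property. Let $G$ be a connected subcubic graph and $P$ a diagonal matrix with entries in $\{0,\pm1\}$. Then there is a connected graph $G'$, with at most $C|V(G)|$ vertices and maximum degree at most $C$, such that $\lambda I-A_{G'}$ has exactly as many negative eigenvalues as $L_G+P$ and has nullity at least that of $L_G+P$.
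\end{proposition}

The one-vertex case already gives Theorem~\ref{thm:radius}. The proof has two stages. Pendant trees let us prescribe diagonal entries approximately, at any finite set of places of $\QQ(\lambda^2)$. An averaging argument then turns these approximations into an exact eigenvector. For Theorem~\ref{thm:mult}(a), we start from a graph of degree $n^{o(1)}$ with second eigenvalue multiplicity $n^{1-o(1)}$. We replace each vertex by a subcubic network that has exactly the response of a star.

Section~\ref{sec:trees} contains the approximation by trees, and Section~\ref{sec:radius} proves Proposition~\ref{prop:simulate}. Section~\ref{sec:dom} proves Theorem~\ref{thm:mult}(a). Section~\ref{sec:nondom}, which can be read independently, proves Theorem~\ref{thm:mult}(b) and (c). We deduce Theorem~\ref{thm:main} in Section~\ref{sec:equi}.

\section{Approximation by rooted trees}\label{sec:trees}

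In this section and the next, $\lambda>3/\sqrt2$ is dominant and $K=\QQ(\lambda^2)$. We call the inclusion $K\subset\RR$ the \emph{main place}. Every other archimedean place is real and sends $\lambda^2$ to $\mu^2$ for some $0<\mu<\lambda$. Here $\mu\ne2$, because $4$ has no other conjugate.

For a rooted tree $T$, let $r_T(\mu)$ be the diagonal entry of $(\mu I-A_T)^{-1}$ at the root. This is an odd rational function of $\mu$. We allow the empty tree, which has $r_T=0$ and satisfies every upper bound on $\lambda_1$. If deleting the root leaves rooted trees $T_i$, then elimination gives
$$r_T(\mu)=\tau_\mu\Big(\sum_i r_{T_i}(\mu)\Big),\qquad\text{where }\tau_\mu(r)=\frac1{\mu-r}.$$
Moreover, $\lambda_1(A_T)<\mu$ if and only if the same holds for every $T_i$ and $\sum_i r_{T_i}(\mu)<\mu$. In that case $r_T$ is positive and decreasing on $[\mu,\infty)$.

When $\lambda_1(A_T)<\lambda$, put $s_T=r_T(\lambda)/\lambda\in K$. At the real place given by $\mu$, its image is $r_T(\mu)/\mu$. The recursion becomes
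$$s_T=\Psi\Big(\sum_i s_{T_i}\Big),\qquad\text{where }\Psi(s)=\frac1{\lambda^2(1-s)}.$$
For $\mu>2$, the M\"obius map $\tau_\mu$ has an attracting fixed point $\xi_\mu<1$ and a repelling fixed point $1/\xi_\mu$, where $\xi_\mu+1/\xi_\mu=\mu$. The hypothesis $\lambda>3/\sqrt2$ says that $\xi_\lambda<1/\sqrt2$.

\begin{proposition}\label{prop:dense}
Let $V$ be a finite set of places of $K$ other than the main place. The closure of $\{s_T:\lambda_1(A_T)<\lambda\}$ in $\RR\times\prod_{v\in V}K_v$ contains $[\xi_\lambda/\lambda,\infty)\times\prod_{v\in V}K_v$.
\end{proposition}

We use the following theorem of Salez, valid for every nonzero totally real algebraic integer $\lambda$.

\begin{theorem}[{\cite[Section 2]{Sal}}]\label{thm:salez}
Suppose a subset of $\QQ(\lambda^2)$ contains $0$, is closed under addition, and contains $\Psi(s)$ whenever it contains $s\ne1$. Then it is all of $\QQ(\lambda^2)$.
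\end{theorem}

A \emph{$j$-step} replaces $T$ by a tree whose new root is adjacent to the old root and to $j$ new leaves. It acts on $r_T(\mu)$ by $r\mapsto\tau_\mu(r+j/\mu)$, and on $s_T$ by a M\"obius map defined over $K$. The next lemma is a form of Shearer's caterpillar construction \cite{She}.

\begin{lemma}\label{lem:shearer}
Let $\mu^2>2+\sqrt5$, $a_0>\xi_\mu$, and $\varepsilon>0$. There are $a>\xi_\mu$ and a finite sequence of steps that turns every tree $T$ with $\lambda_1(A_T)<\mu$ and $r_T(\mu)\le a$ into a tree $T'$ with $\lambda_1(A_{T'})<\mu$ and $|r_{T'}(\mu)-a_0|<\varepsilon$.
\end{lemma}

\begin{proof}
Write $\xi=\xi_\mu$ and $\beta=\xi+1/\mu$. The hypothesis on $\mu$ is equivalent to $\xi^4+\xi^2<1$, and so is each of the inequalities
$$\beta<1/\xi,\qquad \delta:=2/\beta-\mu+1/\mu>0.$$
Given $a_k>\xi$, let $b_k=\mu-1/a_k>\xi$. Choose the integer $j_k\ge0$ for which $a_{k+1}:=b_k-j_k/\mu$ lies in $(\xi,\beta]$. Then $a_k=\tau_\mu(a_{k+1}+j_k/\mu)$.

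Apply the steps $j_{N-1},\dots,j_0$ to a tree with $r_T(\mu)\le a_N$. The successive values are at most $a_{N-1},\dots,a_0$, and the top eigenvalue stays below $\mu$. Since $\tau_\mu'=(\tau_\mu)^2$, the final value is within $\beta\prod_{k<N}a_k^2$ of $a_0$. It remains to make this product small.

Let $h(x)=\mu x-1-x^2$. It is positive on $(\xi,1/\xi)$, an interval containing $a_k$ and $b_k$ for $k\ge1$. We have $h(a_k)=a_k^2h(b_k)$, so
$$\prod_{k=1}^Na_k^2=\frac{h(a_1)}{h(b_N)}\prod_{k=1}^{N-1}\frac{h(a_{k+1})}{h(b_k)}.$$
A factor with $j_k=0$ equals $1$. If $j_k\ge1$, then $b_k\le\mu-1/\beta$ gives
$$h(b_k)-h(a_{k+1})=(b_k-a_{k+1})(\mu-b_k-a_{k+1})\ge\delta/\mu.$$
So that factor is at most a constant less than $1$, and $h(b_k)\ge\delta/\mu$. Finally, $j_k\ge1$ infinitely often, since otherwise $a_k\to1/\xi>\beta$. The product therefore tends to $0$ along those $N$ with $j_N\ge1$.
\end{proof}

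Call $T$ \emph{small} if $\lambda_1(A_T)<\lambda$ and $r_T(\lambda)\le1/\sqrt2$, and let $\cB=\{s_T:T\text{ is small}\}$. For each $c<1/\xi_\lambda$, any sufficiently large number of $0$-steps makes all trees with $\lambda_1(A_T)<\lambda$ and $r_T(\lambda)\le c$ small. Since $2/\sqrt2<1/\xi_\lambda$, we can do the same after joining two small trees to a new root. Hence there is $\ell_0\ge1$ such that
\begin{equation}\label{eq:closed}
0\in\cB,\qquad\Psi(\cB)\subset\cB,\qquad\Psi^\ell(\cB+\cB)\subset\cB\ \text{ for }\ell\ge\ell_0.
\end{equation}
From here on, powers of M\"obius maps denote iterates.

\begin{lemma}\label{lem:one-place}
The set $\cB$ is dense in $K_v$ for each place $v$ other than the main place.
\end{lemma}

\begin{proof}
Suppose first that $v$ is finite. Scaling by $\lambda$ conjugates $\Psi$ to $\tau_\lambda$, whose matrix lies in $\SL_2(\ZZ[\lambda])$. This matrix has finite order modulo every positive integer, so $\Psi^{N!}(s)\to s$ for each $s\in K_v$. By \eqref{eq:closed}, the closure of $\cB$ is closed under addition. By Theorem~\ref{thm:salez}, it contains $K$.

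Now let $v$ be the real place given by $\mu<\lambda$. Recall that an elliptic M\"obius map of infinite order has dense orbits in $\PP^1(\RR)$.

If $\mu<2$, then $\Psi$ is elliptic at $v$. It has infinite order because it is hyperbolic at the main place. So the points $\Psi^j(0)\in\cB$ are dense.

If $4<\mu^2\le17/4$, use a $1$-step followed by five $0$-steps. The map $r\mapsto\tau_\mu^6(r+1/\mu)$ has a matrix of determinant $1$ and trace
$$z^3-7z^2+13z-5,\qquad z=\mu^2.$$
This polynomial increases for $z\ge4$ and takes the values $-1$, $37/64$, $23/8$ at $z=4$, $17/4$, $9/2$. So the map is elliptic at $v$ and hyperbolic at the main place. Iterating it from the empty tree gives values dense at $v$. At the main place, $r\le0.8$ implies $r+1/\lambda<1.272$, and six applications of $\tau_\lambda$ give values at most
$$1.18,\quad1.07,\quad0.96,\quad0.87,\quad0.8,\quad0.76.$$
Thus all these trees have $\lambda_1(A_T)<\lambda$ and $r_T(\lambda)\le0.8$. A fixed number of further $0$-steps makes them small and preserves density.

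If $\mu^2>17/4$, then Lemma~\ref{lem:shearer} applies. Choose $c$ with $1/\xi_\mu<c<1/\xi_\lambda$. The trees with $\lambda_1(A_T)<\mu$ and $r_T(\mu)\le c$ have values $r_T(\mu)$ dense in $[\xi_\mu,c]$. They satisfy $r_T(\lambda)\le c$, so they become small after $\ell$ further $0$-steps for every large $\ell$. Any real $y\ne\xi_\mu$ has $\tau_\mu^{-\ell}(y)\to1/\xi_\mu$, so it lies in $\tau_\mu^\ell([\xi_\mu,c])$ for large $\ell$. This proves density.
\end{proof}

\begin{lemma}\label{lem:many-places}
For $V$ as in Proposition~\ref{prop:dense}, the set $\cB$ is dense in $\prod_{v\in V}K_v$.
\end{lemma}

\begin{proof}
We use induction on $|V|$, and may assume $|V|\ge2$. Let $Z$ be the closure of $\cB$ in the compact space $\prod_{v\in V}\PP^1(K_v)$. By induction, $Z$ projects onto every proper subproduct. Put $\Phi=\Psi^{\ell_0}$. It does not fix $\infty$, so $c=\Phi(\infty)$ and $c'=\Phi^{-1}(\infty)$ lie in $K$. By \eqref{eq:closed}, we have $\Psi(Z)\subset Z$. Also $\Phi(z+z')\in Z$ whenever $z,z'\in Z$ have no common infinite coordinate.

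A \emph{slab} is the set of all points with a given value in one coordinate $v$. It suffices to find a slab in $Z$. Indeed, after applying $\Phi$ if necessary, its value $a$ is finite. Then $Z$ contains the slab with value $\Phi(a+s)$ for each $s\in\cB$, and these values are dense by Lemma~\ref{lem:one-place}.

If some $z\in Z$ has exactly one infinite coordinate, then $\Phi(z+\cB)$ is dense in a slab, by induction. So assume that there is no such point.

Suppose $|V|\ge3$, and take distinct $v,w,w'\in V$. There is a point of $Z$ with coordinate $\infty$ at $v$ and any prescribed finite coordinates outside $\{v,w\}$. Its coordinate at $w$ must be $\infty$. Applying $\Phi$ and taking the closure, we see that $Z$ contains every point equal to $c$ at $v$ and $w$. The same holds for $v$ and $w'$. Adding finite points of these two kinds and applying $\Phi$ gives a dense subset of the slab with value $\Phi(2c)$ at $v$.

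Suppose finally that $V=\{v,w\}$. Let $(a,b),(a,b')\in Z$ be finite points, and choose $(c'-a,b'')\in Z$. Adding this point to the other two and applying $\Phi$ gives points with infinite first coordinate. Their second coordinates must be infinite too, so $b+b''=c'=b'+b''$. Thus $Z$ is the graph of a function $F$, with $F(0)=0$ and $F(K_v)\subset K_w$. The closure properties of $Z$ show that $F$ commutes with $\Psi$ and that
$$\Phi(F(a+a'))=F(\Phi(a+a'))=\Phi(F(a)+F(a')).$$
So $F$ is additive. By Theorem~\ref{thm:salez}, $F(s)=s$ for all $s\in K$. But $K$ is dense in $K_v\times K_w$ by weak approximation, so the closed set $Z$ cannot be a graph. This contradiction completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:dense}]
Fix $a_0>\xi_\lambda$ and $\varepsilon>0$, and apply Lemma~\ref{lem:shearer} with $\mu=\lambda$. A fixed number of $0$-steps brings $r_T(\lambda)$ below $a$ for all small $T$. The steps of the lemma then bring it within $\varepsilon$ of $a_0$. The whole operation acts on $s_T$ by one M\"obius map over $K$. So the resulting values are still dense in $\prod_{v\in V}K_v$, by Lemma~\ref{lem:many-places}.
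\end{proof}

\section{Prescribed spectral radius}\label{sec:radius}

Since $\lambda$ may be barely larger than $3/\sqrt2$, we need a subcubic substitute for a vertex of large degree. The cosets of the subgroups of $\FF_{17}^\times\cong\ZZ/16$ form a binary tree under inclusion. Take a copy of this tree for each $i\in\FF_{17}$, and write its nodes as $(i,C)$. Join $(i,\{j-i\})$ to $(j,\{i-j\})$ for all $i\ne j$, and attach a new leaf, called a \emph{terminal}, to each root. Call this connected subcubic graph $H$. An affine map $x\mapsto cx+e$ acts on it by $(i,C)\mapsto(ci+e,cC)$. So $H$ has a group of automorphisms that is $2$-transitive on the $17$ terminals.

Let $\cO$ be the ring of integers of $K$. The \emph{denominator} of $t\in K$ is the least positive integer $m$ with $mt\in\cO$.

\begin{lemma}\label{lem:gadget}
There is a set $\cT\subset K$ with the following properties.
\begin{enumerate}[(a)]
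\item For each $m\ge1$, the elements of $\cT$ with denominator coprime to $m$ are dense in the part of $K\otimes\RR$ where the main coordinate is less than $20$.
\item Let $\Gamma$ be a connected $16$-regular multigraph, and let $t_v\in\cT$ for each vertex $v$. Then $\diag(t_v)-A_\Gamma$ is equivalent to $\lambda I-A_{G'}$ for a connected graph $G'$. The maximum degree of $G'$ and the ratio $|V(G')|/|V(\Gamma)|$ are bounded in terms of $\lambda$ and the set of values $t_v$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $H_\ell$ be $H$ with each edge replaced by a path of even length $\ell$. Give the $j$th vertex of each path the value $2^{-j/2}+2^{-(\ell-j)/2}$, for $0\le j\le\ell$. This positive vector $f$ satisfies $A_{H_\ell}f\le(3/\sqrt2+o(1))f$ entrywise. So $\lambda_1(A_{H_\ell})\le3/\sqrt2+o(1)$ as $\ell\to\infty$.

By symmetry, the restriction of $(\lambda I-A_{H_\ell})^{-1}$ to the terminals is $aI+bJ$. We have $a,b\in\lambda K$, since $H_\ell$ is bipartite with all terminals on one side. The series $\sum_j\lambda^{-j-1}A_{H_\ell}^j$ converges uniformly for large $\ell$. It shows that $b>0$ and $b\to0$, and, by comparison with a long path, that $a\to\xi_\lambda$. Define
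$$t(r)=(\lambda-2a)\Big(\frac1b-\frac r{1-ar}\Big)-16.$$
Fix $\ell$ so large that $0<a<1$ and $t(\xi_\lambda)>20$. Let $\cT$ consist of the numbers $t(r_T(\lambda))$ for nonempty trees with $\lambda_1(A_T)<\lambda$ and $r_T(\lambda)<1/a$. The map $s\mapsto t(\lambda s)$ is a M\"obius map over $K$, and $t$ maps $(\xi_\lambda,1/a)$ onto an interval containing $(-\infty,20)$. So (a) follows from Proposition~\ref{prop:dense}, with $V$ consisting of the other real places and the places dividing $m$.

For (b), write $t_v=t(r_v)$, where $r_v=r_{T_v}(\lambda)$. Take a copy of $H_\ell$ for each $v$. Join one of its terminals to the root of a copy of $T_v$, and assign the other sixteen to the half-edges at $v$. For each edge of $\Gamma$, add a \emph{middle vertex} adjacent to the two corresponding terminals. This defines the simple graph $G'$.

In $\lambda I-A_{G'}$, eliminate everything except the middle vertices and the roots. The result is $D-bN^\intercal N$. Here $D$ is diagonal, with positive entries $\lambda-2a$ at middle vertices and $1/r_v-a$ at roots. The entry $N_{ve}$ counts the neighbors of $e$ in the copy of $H_\ell$ at $v$. Eliminating either diagonal block of $\left(\begin{smallmatrix}D&N^\intercal\\N&I/b\end{smallmatrix}\right)$ shows that $D-bN^\intercal N$ is equivalent to
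$$\frac Ib-ND^{-1}N^\intercal=\frac Ib-\frac{16I+A_\Gamma}{\lambda-2a}-\diag\Big(\frac{r_v}{1-ar_v}\Big)=\frac{\diag(t_v)-A_\Gamma}{\lambda-2a}.\qedhere$$
\end{proof}

We now pass from approximate to exact equations. We use the Steinitz lemma \cite{GS}: in a $D$-dimensional normed space, vectors of norm at most $1$ with sum zero can be ordered so that all partial sums have norm at most $D$.

\begin{lemma}\label{lem:exact}
For each $p\in\{0,\pm1\}$ there is a finite $8$-regular multigraph $F_p$ with labels $x_v>0$ and $t_v\in\cT$, and with a nonempty set of \emph{special} vertices, all having $x_v=1$, such that
\begin{equation}\label{eq:balance}
(A_{F_p}x)_v=(t_v-8-p_v)x_v\quad\text{for all }v.
\end{equation}
Here $p_v=p$ if $v$ is special and $p_v=0$ otherwise.
\end{lemma}

\begin{proof}
Identify $\cO$ with $\ZZ^D$ and give $K\otimes\RR=\RR^D$ the maximum norm. Choose $\varepsilon>0$ so that every $x$ with $\|x-1\|\le\varepsilon$ lies in $[0.9,1.1]$ at all real places. Put $\eta=\varepsilon/(8D^2)$.

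For such an $x$ and for $p'\in\{0,p\}$, the vectors
\begin{equation}\label{eq:errors}
(t-8-p')x-8,\qquad t\in\cT,
\end{equation}
are dense near $0$ by Lemma~\ref{lem:gadget}(a). So finitely many of them, all of norm less than $\eta$, contain $0$ in the interior of their convex hull. This is an open condition on $x$. By compactness, one finite set $\cT_1\subset\cT$ supplies such vectors for all $x$ and $p'$. Let $m_1$ be a common denominator for $\cT_1$. In the same way we find a second such set $\cT_2$, with a common denominator $m_2$ coprime to $m_1$.

Let $R$ be a large multiple of $m_1m_2$, and set
$$B_i=\{y\in m_i\cO:\|y\|\le\varepsilon R\},\qquad B_i'=\{y\in m_i\cO:\|y\|\le(\varepsilon-2D\eta)R\}.$$
Since $(1-2D\eta/\varepsilon)^D\ge3/4$, we may assume $|B_i|\le2|B_i'|$. A \emph{type} is a pair $\theta=(i,y)$ with $i\in\{1,2\}$ and $y\in B_i$. Its \emph{value} is $R+y$ and its \emph{weight} is $\pi(\theta)=1/|B_i|$. Put $p_\theta=p$ for $\theta=(1,0)$, and $p_\theta=0$ otherwise.

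We claim that each type $\theta$ admits a random list of eight types, with rational probabilities, such that:
\begin{enumerate}[(i)]
\item the values on the list always sum to $t-8-p_\theta$ times the value of $\theta$, for some $t\in\cT$;
\item each type $\theta'$ occurs on the list $4\pi(\theta')$ times in expectation.
\end{enumerate}

Let $\theta=(i_0,y)$. For $t\in\cT_{i_0}$, the vector $(t-8-p_\theta)(R+y)-8R$ lies in $\cO$, and it is $R$ times a vector \eqref{eq:errors}. So $0$ is a rational convex combination of those with norm less than $\eta R$. Clearing denominators gives a sequence $z_1,\dots,z_k$ of such vectors with sum zero. Order it by the Steinitz lemma. Its partial sums $\sigma_j$, indexed by $j\in\ZZ/k$, then have norm at most $D\eta R$. As $m_1$ and $m_2$ are coprime, we can write $\sigma_j=\sigma_{j,1}+\sigma_{j,2}$ with
$$\sigma_{j,i}\in m_i\cO,\qquad\|\sigma_{j,i}\|\le D\eta R+m_1m_2\le2D\eta R.$$
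Choose $j\in\ZZ/k$ and $w_i\in B_i'$ uniformly and independently. The points $w_i+\sigma_{j,i}$ and $w_i+\sigma_{j-1,i}$ lie in $B_i$ and have the same law $\nu_i$, which is at most $1/|B_i'|\le2/|B_i|$ pointwise. Draw $y_i\in B_i$ from the law $2/|B_i|-\nu_i$. Our list is
$$(i,w_i+\sigma_{j,i}),\quad(i,-w_i-\sigma_{j-1,i}),\quad(i,y_i),\quad(i,-y_i)\qquad(i=1,2).$$
Its values sum to $8R+z_j$, which gives (i). The laws of the first and third entries add up to twice the uniform law on $B_i$, as do those of the second and fourth. This gives (ii).

Let $C$ be a sufficiently divisible integer. Create $C\pi(\theta)$ vertices of each type $\theta$, and assign lists to them in exact proportion to their probabilities. Give each vertex eight half-edges, which request the types on its list. The number of half-edges at vertices of type $\theta$ that request $\theta'$ is $4C\pi(\theta)\pi(\theta')$. This is even and symmetric in $\theta,\theta'$, so we can pair the half-edges to meet all requests. Let $x_v$ be the value of $v$ divided by $R$, and call the vertices of type $(1,0)$ special. Then (i) is \eqref{eq:balance}.
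\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:simulate}]
Discard the components of each $F_p$ that have no special vertex. By taking disjoint copies, assume that $F_{-1},F_0,F_1$ have the same even number $r$ of special vertices. For $5\le k\le8$, there is a $k$-regular multigraph $E_k$ on $r$ vertices with second eigenvalue at most $2\sqrt{k-1}$ \cite{MSS}. Its Laplacian is at least $k-2\sqrt{k-1}\ge1$ on vectors with sum zero.

For each vertex $g$ of $G$, take a copy of $F_p$ with $p=P_{gg}$, and name its special vertices $(g,1),\dots,(g,r)$. Add a copy of $E_{8-\deg g}$ on them, and add four loops at each other vertex. Join $(g,i)$ to $(g',i)$ for each edge $gg'$ of $G$ and each $i$. The resulting multigraph $\Gamma$ is connected and $16$-regular. By Lemma~\ref{lem:gadget}(b), it suffices to study $M=\diag(t_v)-A_\Gamma$.

The new edges join vertices with equal labels, so \eqref{eq:balance} gives $(Mx)_v=p_vx_v$. Therefore $\diag(x)M\diag(x)$ is the Laplacian of $\Gamma$ with conductances $x_vx_w$, plus $\diag(p_v)$. Eliminating the vertices that are not special leaves
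$$(L_G+P)\otimes I_r+\bigoplus_{g\in V(G)}\Lambda_g,$$
where $\Lambda_g$ is the Laplacian of $E_{8-\deg g}$ plus another weighted Laplacian. On vectors that do not depend on $i$, this matrix acts as $L_G+P$. On their orthogonal complement it is positive semidefinite, because there $\Lambda_g\succeq I$, while $P\succeq-I$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:radius}]
The conjugates of a graph eigenvalue are eigenvalues of the same graph, so a positive spectral radius is dominant. Conversely, apply Proposition~\ref{prop:simulate} to a single vertex with $P=0$. Then $\lambda I-A_{G'}$ is positive semidefinite and singular.
\end{proof}

\section{Dominant second eigenvalue}\label{sec:dom}

Regard graphs as networks of unit resistors. A \emph{$(k,\rho)$-hub} is a connected subcubic graph with $k$ distinguished leaves, its terminals, on which the response is $(I-J/k)/\rho$. This is the response of a star with $k$ legs of resistance $\rho$. So a hub attached to a network at its terminals may be replaced by that star when computing responses. Forgetting some terminals gives a hub with the same $\rho$.

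\begin{lemma}\label{lem:hub}
For each $k\ge2$ there is a $(k,\rho)$-hub with at most $k^{O(1)}$ vertices, where $\rho$ is rational with numerator and denominator at most $k^{O(1)}$.
\end{lemma}

\begin{proof}
By $2$-transitivity, the graph $H$ of Section~\ref{sec:radius} is a hub. So there is a $(16,\rho_0)$-hub with $\rho_0$ rational.

Suppose we have a $(2q,\rho)$-hub, where $q\ge8$ is a power of $2$. Take a copy of it for each point and each line of the affine plane over $\FF_q$. For each incidence, join unused terminals of the two copies by an edge. Keep one further terminal of each point copy as a terminal of the new graph.

Replace the copies by stars. Each incidence becomes a resistance $R=1+2\rho$ between two centers. Eliminating the center of a line joins each pair of its points by resistance $qR$. Every pair of points lies on one line, so we get a complete graph with all resistances $qR$. This is the response of a star with $q^2$ legs of resistance $R/q$. The new graph is therefore a hub with parameters
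$$\big(q^2,\ \rho+(1+2\rho)/q\big).$$
Its order is at most $3q^2$ times the old order, and the denominator has grown by a factor of at most $q$.

Iteration gives terminal counts $k_0=16$ and $k_{j+1}=k_j^2/4$. Since $k_j^{3/2}\le k_{j+1}\le k_j^2$, we have $\prod_{i\le j}k_i\le k_j^3$, and the bounds on the order and denominator follow. The resistance $\rho$ is at most the order.
\end{proof}

We insert these hubs into the Wenger graphs, whose spectrum was computed by Cioab\u a, Lazebnik, and Li \cite{CLL}.

\begin{proposition}\label{prop:wenger}
Let $q$ be a prime power and $1\le t<q$ an integer. There are a connected subcubic graph $G$ on at most $q^{t+O(1)}$ vertices and a diagonal matrix $P$ with entries in $\{0,\pm1\}$ such that $L_G+P$ has exactly one negative eigenvalue and has nullity $(q-1)\binom qt$.
\end{proposition}

\begin{proof}
We first describe two small components.

\emph{Resistors.} Let $B\ge3$ be an integer, and let $R'\ge2B$ be a multiple of $1/B$. Choose $0\le i<B$ so that $R'+i/B$ is an integer, and take a path of that length. Complete $i$ pairwise disjoint inner edges to $B$-cycles. Each cycle lowers the resistance by $1/B$. We get a subcubic graph with $O(R'+B^2)$ vertices and resistance $R'$ between two leaves.

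\emph{Combs.} Take a path $w_1\cdots w_j$ with a leaf attached to each vertex, and call $w_j$ its \emph{tip}. Let $P$ be $1$ on the leaves and $-1$ on the tip. Eliminating all other vertices of the comb contributes $c_j-1$ to the diagonal entry at the tip, where $c_1=1/2$ and $c_{i+1}=1/2+c_i/(1+c_i)$. Thus the contribution is $-1/X_j$, where $X_1=2$ and $X_{i+1}=4X_i-2$.

Now consider the points of $\FF_q^{t+1}$ and the lines with directions $(1,a,\dots,a^t)$ for $a\in\FF_q$. Their incidence graph is $q$-regular, and it is connected because the directions span the space. Replace each point and line by a $(q+1,\rho)$-hub from Lemma~\ref{lem:hub}, and join terminals along incidences. Put $R=1+2\rho$, and let $B$ be $3(q-t)$ times the denominator of $\rho$. Let $X$ be the least $X_j$ for which
$$R':=X-\rho-\frac R{q-t}\ge2B.$$
Join the spare terminal of each point hub, through a resistor $R'$, to the tip of its own comb of length $j$. All other entries of $P$ are $0$. Since $X,B\le q^{O(1)}$, this graph $G$ has the stated order.

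Eliminate everything except the tips. This is allowed because $P\ge0$ elsewhere. We obtain $\Lambda-I/X$, where $\Lambda$ is the response of the hubs and resistors on the tips. To compute $\Lambda$, replace hubs by stars and eliminate the line centers. On the point centers this gives $R^{-1}\sum_a(I-\Pi_a)$, where $\Pi_a$ averages along lines of direction $(1,a,\dots,a^t)$.

Index the characters of $\FF_q^{t+1}$ by polynomials $f$ of degree at most $t$. The operator $\Pi_a$ fixes the character of $f$ if $f(a)=0$, and kills it otherwise. Each point center is joined to its tip by resistance $\rho+R'$. So $\Lambda$ has eigenvalue $0$ for $f=0$, and eigenvalue
$$\Big(\rho+R'+\frac R{q-z}\Big)^{-1}$$
for a nonzero $f$ with $z$ roots in $\FF_q$. Since $z\le t$, this is at least $1/X$. Equality holds for the $(q-1)\binom qt$ polynomials with $z=t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mult}(a)]
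Let $q$ be the power of $2$ in $[t^t,2t^t)$. Propositions~\ref{prop:wenger} and~\ref{prop:simulate} give a connected graph of bounded degree with second eigenvalue $\lambda$. It has at most $(2t^t)^{t+C}$ vertices, for a constant $C$, and the multiplicity is at least $(q/t)^t\ge t^{t^2-t}$. Choose the largest $t$ with $(2t^t)^{t+C}\le n$. Then $\log n=t^2\log t+O(t\log t)$. So the multiplicity is at least $ne^{-O(t\log t)}$, and $t\log t=O(\sqrt{\log n\log\log n})$.
\end{proof}

\section{Non-dominant second eigenvalue}\label{sec:nondom}

We begin with the upper bound.

\begin{lemma}\label{lem:upper}
Suppose $\lambda>1$ is not dominant. Let $G$ have $N$ vertices, maximum degree at most $\Delta$, and $\lambda_2(A_G)\le\lambda$. Then the multiplicity $m$ of $\lambda$ in $G$ is $O_{\lambda,\Delta}(N^{1-c})$ for some $c=c(\lambda)>0$. If $\lambda$ has a conjugate $\lambda'<-\lambda$, then
$$m=O_{\lambda,\Delta}\big(1+N^{2-\log|\lambda'|/\log\lambda}\big).$$
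\end{lemma}

\begin{proof}
Assume $m\ge2$. Then $\lambda$ is a totally real algebraic integer, and each of its conjugates has multiplicity $m$. No conjugate exceeds $\lambda$, since $\lambda_2(A_G)\le\lambda$. So there is a conjugate $\lambda'<-\lambda$.

Suppose some vertex has degree greater than $\lambda^2$. Its closed neighborhood spans a graph with top eigenvalue greater than $\lambda$. By interlacing, the vertices at distance more than $2$ from it span a graph of spectral radius at most $\lambda$. That graph does not have $\lambda'$ as an eigenvalue, so $m\le\Delta^2+1$ by interlacing again.

Otherwise $\lambda_1(A_G)\le\lambda^2$. For odd $j$ we then have
$$0\le\operatorname{tr}A_G^j\le\lambda^{2j}+N\lambda^j-m|\lambda'|^j.$$
Take the least odd $j\ge1$ with $\lambda^j\ge N$. This gives $m\le2\lambda^4N^{2-\log|\lambda'|/\log\lambda}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mult}(b)]
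For $\lambda<3/\sqrt2$, the multiplicity is $O_{\lambda,\Delta}(1)$ by \cite[Theorem 3]{GL}. All remaining values, including $3/\sqrt2$, are not dominant, so Lemma~\ref{lem:upper} applies.
\end{proof}

We turn to the construction. Let $q=25$, let $h\ge1$, and put $\mathcal R=\FF_q[z]/(z^{2h})$. In $\SL_2(\mathcal R)$, define
$$K_0=\SL_2(\FF_q),\qquad K_1=\left\{\begin{pmatrix}c&0\\b+az&c^{-1}\end{pmatrix}:a,b\in\FF_q,\ c\in\FF_q^\times\right\},\qquad v(a)=\begin{pmatrix}1&0\\az&1\end{pmatrix}.$$
Call the cosets $K_0g$ \emph{points} and the cosets $K_1g$ \emph{blocks}. A point lies on a block if the cosets meet. The set $Y$ of points has size $q^{3(2h-1)}$. Each point lies on $q+1$ blocks, and the block $K_1g$ has the $q$ points $K_0v(a)g$, for $a\in\FF_q$. Changing the representative $g$ changes this coordinate by a map $a\mapsto c^2a+a_0$. Let $B$ be the point--block incidence matrix.

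This incidence graph was studied by Morgenstern \cite{Mor2}. Its expansion comes from the following consequence of Drinfeld's theorem \cite{Dri}. Let $\Gamma_h$ be the kernel of the reduction $\SL_2(\FF_q[z])\to\SL_2(\mathcal R)$. It acts on the $(q+1)$-regular Bruhat--Tits tree over $\FF_q((1/z))$, as the principal congruence subgroup of level $z^{2h}$ in $\operatorname{PGL}_2(\FF_q[z])$.

\begin{theorem}[\cite{Mor1}]\label{thm:ramanujan}
Consider the square-summable functions on the $\Gamma_h$-orbits of vertices of the tree, each orbit weighted by the inverse of the order of a stabilizer. On the orthogonal complement of the functions constant on each side of the bipartition, the adjacency operator has norm at most $2\sqrt q$.
\end{theorem}

The quotient of the tree by $\SL_2(\FF_q[z])$ is a ray. Its first two vertices have stabilizers $K_0$ and $K_1$, viewed as groups of polynomial matrices \cite[Section II.1.6]{Ser}. Both meet $\Gamma_h$ trivially. So the part of the quotient by $\Gamma_h$ above these two vertices is our incidence graph, with all weights $1$. Extending a function on $Y$ by zero, we conclude that
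\begin{equation}\label{eq:expand}
\|B^\intercal f\|\le2\sqrt q\,\|f\|\quad\text{whenever }\sum_{y\in Y}f(y)=0.
\end{equation}

\begin{proposition}\label{prop:theta}
There are symmetric $Y\times Y$ matrices $S$ and $U$ with even integer entries such that:
\begin{enumerate}[(a)]
\item $|S_{yy'}|\le U_{yy'}$ for all $y,y'$, and each row of $U$ has at most $625$ nonzero entries;
\item $U$ has row sums $3900$, and its other eigenvalues lie in $[0,600]$;
\item $\|S\|=650$, and $650$ is an eigenvalue of $S$ of multiplicity at least $12|Y|^{1/3}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $U=6BB^\intercal$. Then (b) follows from \eqref{eq:expand}.

Let $\chi$ be the quadratic character of $\FF_{25}$, with $\chi(0)=0$; note that $\chi(-1)=1$. The Gauss sum $\sum_a\chi(a)\psi(a)$ takes both values $\pm5$ as $\psi$ ranges over nontrivial additive characters. Fix $\psi$ for which it is $5$. Consider the symmetric matrix
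$$T_{ab}=1+5\chi(a-b),\qquad a,b\in\FF_{25}.$$
The function $a\mapsto\psi(\beta a)$ is an eigenvector of $T$. Its eigenvalue is $25$ if $\beta$ is a square, including $0$, and $-25$ otherwise. The matrix is invariant under $a\mapsto c^2a+a_0$, so we may place a copy of it on each block. Let $S$ be the sum of these copies. Each point lies on $26$ blocks, so $\|S\|\le650$ and $S_{yy}=26$. The off-diagonal entries of $T$ are $6$ and $-4$. So $S$ has even entries and (a) holds.

Write $y\in\mathcal R^2$ as a column with entries $\sum a_iz^i$ and $\sum b_iz^i$, and define
$$Q(y)=\sum_{i=0}^{h-1}\big(a_ib_{2h-1-i}-b_ia_{2h-1-i}\big).$$
Each summand is a determinant, so $Q$ is $K_0$-invariant. The matrix $v(s)$ replaces $b_i$ by $b_i+sa_{i-1}$, where $a_{-1}=0$. The resulting change in $Q$ telescopes:
$$Q(v(s)y)-Q(y)=s\sum_{i=0}^{h-1}\big(a_ia_{2h-2-i}-a_{i-1}a_{2h-1-i}\big)=sa_{h-1}^2.$$
For $x\in\mathcal R^2$, define $f_x(K_0g)=\psi(Q(gx))$. On every block, $f_x$ is a multiple of $s\mapsto\psi(\beta s)$ for some square $\beta$. Hence $Sf_x=650f_x$.

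It remains to find many independent $f_x$. Let the entries $x_1,x_2$ of $x$ be polynomials of degree less than $h$, with $x_1(0)\ne0$. For $X=\left(\begin{smallmatrix}a&b\\c&-a\end{smallmatrix}\right)$ over $\mathcal R$, the matrix $g=I+z^hX$ lies in $\SL_2(\mathcal R)$. For this $g$, the value $Q(gx)$ is the coefficient of $z^{h-1}$ in
$$\det(x,Xx)=cx_1^2-2ax_1x_2-bx_2^2.$$
So $X\mapsto f_x(K_0g)$ is an additive character. It determines $x_1^2$ and $x_1x_2$ modulo $z^h$, and hence determines $x$ up to sign. Distinct characters are linearly independent. The eigenspace therefore has dimension at least $(q-1)q^{2h-1}/2=12|Y|^{1/3}$.
\end{proof}

We now prove Theorem~\ref{thm:mult}(c), with some freedom in the number of vertices that will let us reach every dimension. The matrix $\left(\begin{smallmatrix}1&2u\\2u&-3\end{smallmatrix}\right)$ behind the proof is a quotient of the sign matrix in \cite[Section 5]{Sch}.

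\begin{theorem}\label{thm:regular}
Let $u\ge10^5$ be an integer and $\lambda=2\sqrt{u^2+1}-1$. There are positive integers $d\le12u+3$ and $r_0$ with the following property. For all $h\ge1$ and all even $r\ge r_0$, some connected $d$-regular graph on $4r|Y|$ vertices has second eigenvalue $\lambda$ with multiplicity at least $12|Y|^{1/3}$, where $|Y|=25^{3(2h-1)}$.
\end{theorem}

\begin{proof}
Write $2u=650t+e$ with $0\le e<650$, and set
$$M_+=\begin{pmatrix}3I&tU+eI\\tU+eI&3I\end{pmatrix},\qquad M_-=\begin{pmatrix}I&tS+eI\\tS+eI&-3I\end{pmatrix},$$
$$M=\frac12\begin{pmatrix}M_++M_-&M_+-M_-\\M_+-M_-&M_++M_-\end{pmatrix}.$$
By Proposition~\ref{prop:theta}, $M$ is a symmetric nonnegative integer matrix. Each row has at most $1252$ nonzero entries, with sum $d=3+3900t+e\le12u+3$. The spectrum of $M$ is the union of those of $M_+$ and $M_-$.

Apart from one copy of $d$, the eigenvalues of $M_+$ are at most $3+600t+e<2u-1<\lambda$. The eigenvalues of $M_-$ are $-1\pm\sqrt{4+(ts+e)^2}$, where $s$ runs over the eigenvalues of $S$. The largest of these is $\lambda$, attained at $s=650$. So $\lambda_2(M)=\lambda$, with the required multiplicity.

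To obtain a simple graph, we use Friedman's theorem \cite{Fri}. It implies that for each $w\le d$ and all large even $r$, there is a simple $w$-regular graph on $r$ vertices whose adjacency matrix $E_w$ has norm at most $3\sqrt w$ on vectors with sum zero. (For $w\le9$ this is trivial.) Replace each entry $w$ of $M$ by $E_w$. The result is the adjacency matrix of a simple $d$-regular graph. It acts as $M$ on vectors that are constant on each group of $r$ vertices. On the orthogonal complement, its norm is at most
$$\max_i\sum_j3\sqrt{M_{ij}}\le3\sqrt{1252(12u+3)}<2u-1<\lambda.$$
Thus its second eigenvalue is $\lambda$. It is connected because $\lambda<d$.
\end{proof}

Fixing $r$ and varying $h$ gives Theorem~\ref{thm:mult}(c), since consecutive orders differ by the constant factor $25^6$.

\section{Application: Equiangular lines}\label{sec:equi}

We use the standard translation between lines and graphs.

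\begin{lemma}[{\cite[Lemma 3.1 and Theorem 2.1]{JTYZZ}}]\label{lem:lines}
Let $\lambda=(1-\alpha)/(2\alpha)$. There are $N$ lines in $\RR^n$ with pairwise angle $\arccos\alpha$ if and only if there is an $N$-vertex graph $G$ for which $\lambda I-A_G+J/2$ is positive semidefinite of rank at most $n$. The graph may be chosen with maximum degree bounded in terms of $\alpha$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(a) If $\lambda<3/\sqrt2$, then $N_\alpha(n)=n+O_\alpha(1)$ by \cite[Theorem 2(b)]{GL}. Otherwise $\lambda$ is not dominant, by Theorem~\ref{thm:radius} and the fact that $3/\sqrt2$ is not an algebraic integer. Let $N=N_\alpha(n)$ and take a bounded-degree graph $G$ from Lemma~\ref{lem:lines}. Since $J$ has rank $1$, we have $\lambda_2(A_G)\le\lambda$, and $\lambda I-A_G$ has rank at most $n+1$. Lemma~\ref{lem:upper} gives $N\le n+1+O_\alpha(N^{1-c})$, where we may take $c<1$. Hence $N=O_\alpha(n)$, and (a) follows.

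(b) The conjugate of $\lambda$ is $-\lambda-2$. So the upper bound follows from the same argument and the explicit estimate in Lemma~\ref{lem:upper}.

For the lower bound, let $n$ be large, and take $d$ and $r_0$ from Theorem~\ref{thm:regular}. Choose the largest $h$ with $|Y|\le n/(100r_0)$, and put $m=12|Y|^{1/3}$. Then $m=\Omega_\alpha(n^{1/3})$. Choose the largest even $r$ with $N:=4r|Y|\le n+m$. Then $r\ge r_0$, and
$$s:=n+m-N<8|Y|\le N/10.$$
Let $G$ be the $N$-vertex graph of Theorem~\ref{thm:regular} together with $s$ isolated vertices, and let $W=\lambda I-A_G+J/2$.

Consider the vectors that sum to zero both on the regular part and on the isolated vertices. On this invariant subspace, $W$ acts as $\lambda I-A_G$. So it is positive semidefinite there, with nullity at least $m$. On the orthogonal complement, in the basis of normalized indicator vectors, it acts as
$$\begin{pmatrix}\lambda-d+N/2&\sqrt{Ns}/2\\\sqrt{Ns}/2&\lambda+s/2\end{pmatrix},$$
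with the second row and column omitted if $s=0$. The diagonal entries are positive. Since $d-\lambda\le6\lambda$, the determinant is
$$\frac{\lambda N}2-(d-\lambda)\Big(\lambda+\frac s2\Big)\ge\frac{\lambda N}5-6\lambda^2>0.$$
Thus $W$ is positive semidefinite, has order $n+m$, and has rank at most $n$. By Lemma~\ref{lem:lines}, $N_\alpha(n)\ge n+m$.
\end{proof}

\end{document}
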